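\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{problem}[definition]{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\dv}{\operatorname{\mathbf{dim}}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
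\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{\tilde f}
\newcommand{\tI}{\tilde I}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}
\title{Products of conjugacy classes of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the identity is a product of matrices taken in prescribed conjugacy classes of $\GL(n)$. For arbitrary classes over an algebraically closed field, this happens exactly when a product of Schur functions occurs in a product of plethysms indexed by the roots of a star-shaped graph. The same criterion holds for split classes over large finite fields. For semisimple classes, and for closures of arbitrary classes, we solve the problem over every finite field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
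Throughout, $n\geq1$ and $k\geq2$ are integers, $K$ is a field with algebraic closure $\overline K$, and $\F_q$ is the field with $q$ elements. For partitions and symmetric functions we follow \cite{Mac95}. In particular $\mu'$ is the conjugate of $\mu$, and the plethysm $h_m[g]$ is the character of the $m$-th symmetric power of a representation with character $g$.

\subsection{Products of classes and the approach of Crawley-Boevey}
We study the following question.

\begin{problem}\label{problem}
Given a tuple $\bC=(C_1,\ldots,C_k)$ of conjugacy classes of $\GL(n,K)$, are there matrices $A_i\in C_i$ with $A_1\cdots A_k=I_n$?
\end{problem}

Such matrices will be called a \emph{solution} of $\bC$. For $k=3$ and $K=\F_q$, the problem asks which structure coefficients of the center of $\C\GL(n,\F_q)$ are non-zero. M\'eliot \cite{Mel14} computed the products of two classes of degree $1$. He pointed out that it is already hard to find which classes occur, and suggested that a general rule should involve the arithmetic and the Galois theory of polynomials. The dependence of the coefficients on $n$ has since been clarified \cite{WW19,KR21}, but this says little about which of them vanish.

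Over $\C$, a solution is a local system on a punctured sphere with prescribed monodromy, and two variants of the problem have been solved. The Deligne--Simpson problem asks for an \emph{irreducible} solution. After the work of Simpson, Katz and Kostov (see \cite{Kos04}), it was settled by Crawley-Boevey with Shaw and with Hubery, and by Shu \cite{CBS06,CBH25,Shu25}. Crawley-Boevey \cite{CB04} also determined when there is a solution in the \emph{closures} of the classes. Both answers are given by a Kac--Moody root system.

Neither variant answers Problem \ref{problem}. A solution is in general an iterated extension of irreducible ones, and one has to know which Jordan forms the extensions can produce. This was understood for special classes, such as rank one perturbations \cite{Tho80}, unipotent matrices of index $2$ \cite{WW91} and cyclic matrices \cite{Lev93}. Over finite fields, the solutions have been counted for generic classes \cite{HLRV11,Let15} and for split semisimple classes \cite{Sco24}, and character bounds apply to large classes \cite{LT24}. As far as we know, no general criterion was available, even over $\C$.

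\subsection{Polypartitions, weights and roots}
For $x\in\overline K^\times$, let $\mu_i(x)$ be the partition that lists the sizes of the Jordan blocks of $C_i$ with eigenvalue $x$. The class is \emph{split} if its eigenvalues lie in $K$. Its \emph{closure} $\overline{C_i}$ consists of the matrices over $K$ with the same characteristic polynomial, whose partitions are dominated by the $\mu_i(x)$. Semisimple classes are closed.

\begin{definition}
A weight of rank $r$ is a finitely supported family of integers $\beta=(\beta_{i,x,l})$, with $1\leq i\leq k$, $x\in\overline K^\times$ and $l\geq1$, such that $\sum_{x,l}\beta_{i,x,l}=r$ for each $i$. We set
$$\det\beta=\prod_{i,x,l}x^{\beta_{i,x,l}},\qquad(\beta,\beta)=\sum_{i,x,l}\beta_{i,x,l}^2-(k-2)r^2 .$$
The weight of the tuple $\bC$ is $\alpha(\bC)=(\mu_i(x)'_l)$.
\end{definition}

For each $i$, arrange a finite set of pairs $(x,l)$ containing the support of $\beta$ in a list, and let $\beta_{i1},\ldots,\beta_{iw_i}$ be the corresponding entries. Let $Q$ be the star-shaped graph with center $0$ and legs $[i,1],\ldots,[i,w_i-1]$. Write $r$ at the center, and $r-\beta_{i1}-\cdots-\be_{ij}$ at the vertex $[i,j]$. This identifies weights with the root lattice of the Kac--Moody algebra of $Q$, with its usual bilinear form. By a \emph{root} we always mean a positive root. It is \emph{real} if $(\beta,\beta)=2$, and \emph{imaginary} if $(\beta,\beta)\leq0$.

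The reflection at $[i,j]$ exchanges $\beta_{ij}$ and $\beta_{i,j+1}$. So, in positive rank, the notion of root does not depend on the lists, and it is easy to test. A weight with a negative entry is not a root. If the entries are non-negative and $r=1$, it is a real root. Otherwise let $d=\sum_i\max_{x,l}\beta_{i,x,l}-(k-2)r$. If $d\leq0$, then $\beta$ is an imaginary root. If $d>0$, subtract $d$ from $r$ and from one maximal entry for each $i$, and start again.

A tuple $\bD$ of $k$ classes of the same size is called a \emph{root tuple}, real or imaginary, if $\alpha(\bD)$ is a root of determinant $1$. With one alphabet $Z_{i,x}$ for each pair $(i,x)$, we attach to every tuple the symmetric function
$$s_\bC=\prod_{i,x}s_{\mu_i(x)'}(Z_{i,x}).$$

\begin{theorem}\label{main}
Let $K$ be algebraically closed, of any characteristic. A tuple $\bC$ has a solution if and only if there are distinct root tuples $\bD_t$ and integers $m_t\geq1$ such that $s_\bC$ occurs in the Schur expansion of
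\begin{equation}\label{criterion}
\prod_{\bD_t\ \mathrm{real}}h_{m_t}[s_{\bD_t}]\ \prod_{\bD_t\ \mathrm{imaginary}}(s_{\bD_t})^{m_t}.
\end{equation}
\end{theorem}

Only the root tuples of size at most $n$ whose eigenvalues occur in $\bC$ can contribute, so this is a finite test. Two consequences are immediate. Every root tuple has a solution in the classes themselves. And if the Kronecker coefficient of $(\lambda',\mu',\nu')$ is non-zero, then there are unipotent matrices of Jordan types $\lambda,\mu,\nu$ with product $I_n$: take the root tuple of size $1$ with all eigenvalues equal to $1$.

\begin{theorem}\label{split}
There is an integer $q_0(n,k)$ such that Theorem \ref{main} holds over $\F_q$ for all split classes, as soon as $q\geq q_0(n,k)$.
\end{theorem}

For closures, both restrictions disappear. When $K=\F_q$, let $\sigma$ act on weights through the Frobenius map $x\mapsto x^q$.

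\begin{theorem}\label{allq}
Let $q$ be any prime power, and let $C_1,\ldots,C_k$ be any classes of $\GL(n,\F_q)$. Then $I_n\in\overline{C_1}\cdots\overline{C_k}$ if and only if
\begin{equation}\label{traces}
\alpha(\bC)=\sum_t\left(\beta_t+\sigma\beta_t+\cdots+\sigma^{d_t-1}\beta_t\right)
\end{equation}
for some integers $d_t\geq1$ and some roots $\beta_t$ of positive rank, with $\sigma^{d_t}\beta_t=\beta_t$ and $\det\beta_t=1$. In particular, this solves Problem \ref{problem} for semisimple classes over every finite field.
\end{theorem}

\subsection{Outline of the paper}
\begin{itemize}
\item In Section \ref{secmodules}, we view complex solutions as modules. We show that the components of the variety of modules with a given non-rigid part form a piece of Kashiwara's crystal $B(\infty)$. Having exactly the prescribed Jordan forms is a highest weight condition in this crystal.
\item In Section \ref{secroots}, we translate this condition into \eqref{criterion}, which proves Theorem \ref{main} over $\C$.
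\item In Section \ref{secfinite}, we count solutions over $\F_q$. The count transfers Theorem \ref{main} to other fields, and a congruence modulo $q$ gives Theorem \ref{allq}.
\item Section \ref{secexamples} works out some examples.
\end{itemize}

\begin{remark}
The crystal argument adapts that of Kashiwara and Saito \cite{KS97} for preprojective algebras. Treating a non-rigid module as an additional vertex is inspired by Crawley-Boevey's treatment of framings and by Nakajima's work on branching \cite{Nak09}. The shape of \eqref{criterion} was suggested by the generalized Kac--Moody algebras of \cite{DHS23} and by Letellier's formula for tensor products of unipotent characters \cite{Let13}, although we use neither. The counting formula of Section \ref{secfinite} extends those of \cite{HLRV11,Let15,Sco24}, by the same method.
\end{remark}

\begin{remark}
Theorem \ref{split} fails without its hypotheses on $q$ and on the eigenvalues; see \S\ref{limits}. For classes over $\F_q$ that are covered neither by it nor by the semisimple case of Theorem \ref{allq}, we obtain an exact count of the solutions, but no criterion for its vanishing.
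\end{remark}

\subsection{List of common notations}\mbox{}

\begin{center}
\begin{tabular}{lp{10.5cm}}
$p(\beta)$ & $1-\frac12(\beta,\beta)$\\
$J$ & vertices of the legs that separate two equal eigenvalues\\
$S_a$, $\delta_a$ & distinguished modules and their dimension vectors\\
$I$, $\tI$ & indices of the rigid simple modules, of all the $S_a$\\
$X_\nu$ & modules filtered by the $S_a$, with multiplicities $\nu$\\
$E_a,F_a,H_a$ & Chevalley generators\\
$V_\beta$, $V(\gamma)$ & irreducible modules for the Lie algebras attached to $J$, to $I$\\
$\Phi(\beta)$ & weighted number of solutions in closures over $\F_q$
\end{tabular}
\end{center}

\section{Solutions as modules, and their crystal}\label{secmodules}
In this section and the next, $K=\C$. We fix $\bC$, and we write $\Xi_i$ for the set of eigenvalues of $C_i$. We list the pairs $(x,l)\in\Xi_i\times\{1,\ldots,n\}$ by $x$ first and then by increasing $l$, and we denote by $\xi_{ij}$ the first coordinate of the $j$-th pair. This defines $Q$, and all weights are supported on these lists. Let $J$ be the set of vertices $[i,j]$ with $\xi_{ij}=\xi_{i,j+1}$.

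\subsection{The multiplicative preprojective algebra}
A \emph{module} $M$ consists of finite-dimensional spaces $M_0$ and $M_{ij}$, with the conventions $M_{i0}=M_0$ and $M_{iw_i}=0$; of endomorphisms $A_{ij}$ of $M_{ij}$; and of maps $u_{ij}:M_{ij}\to M_{i,j-1}$ and $d_{ij}:M_{i,j-1}\to M_{ij}$. They are subject to the relations
$$u_{ij}d_{ij}=A_{i,j-1}-\xi_{ij},\qquad d_{ij}u_{ij}=A_{ij}-\xi_{ij}\quad(1\leq j\leq w_i),\qquad A_{10}\cdots A_{k0}=1.$$
After rescaling the $d_{ij}$, these are the modules over a multiplicative preprojective algebra of $Q$ \cite[\S8]{CBS06}. The dimension vector $\dv M$ is a weight. The modules of dimension vector $\beta$ form a variety $\Rep(\beta)$, acted upon by the product $\GL(\beta)$ of the linear groups at the vertices. We use the following results from \cite[Theorems 1.6, 1.8, 1.10 and 1.11]{CBS06} and \cite[Theorem 1.3]{CB04}.

\begin{itemize}
\item[(A)] For all modules $M$ and $N$,
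$$\dim\Ext^1(M,N)=\dim\Hom(M,N)+\dim\Hom(N,M)-(\dv M,\dv N).$$
\item[(B)] The dimension vector $\beta$ of a simple module is a root of determinant $1$, and the simple modules form a subset of $\Rep(\beta)$ of dimension $\dim\GL(\beta)-1+2p(\beta)$.
\item[(C)] Let $\beta$ be a root of determinant $1$ with $\Rep(\beta)\neq\emptyset$. If $p(\beta)>\sum_tp(\beta_t)$ for every decomposition of $\beta$ into two or more roots $\beta_t$ of determinant $1$, then $\Rep(\beta)$ contains a simple module.
\item[(D)] A tuple $\bD$ has a solution in the closures of its classes if and only if $\alpha(\bD)$ is a sum of roots of determinant $1$, possibly of rank $0$.
\end{itemize}

By (A), the dimension vectors of two non-isomorphic simple modules have a non-positive product. A simple module is \emph{rigid} if its dimension vector is real. It then has no self-extension, and it is determined by its dimension vector. By (B), a non-rigid simple module shares its dimension vector with infinitely many others.

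Let $(S_a)_{a\in I}$ be the finite family of the rigid simple modules of rank at most $n$, and put $\delta_a=\dv S_a$. There is a one-dimensional module at each vertex $v\in J$, so we may regard $J$ as a subset of $I$. A module $M$ is \emph{strict} if $\Hom(M,S_v)=\Hom(S_v,M)=0$ for all $v\in J$.

\begin{lemma}\label{dictionary}
A tuple $\bD$ has a solution if and only if there is a strict module of dimension vector $\alpha(\bD)$.
\end{lemma}
\begin{proof}
A root of rank $0$ is an interval in a leg, and it has determinant $1$ exactly when this interval lies in $J$. If the interval has several vertices, the root has product $1$ with each end vertex, so it is not the dimension vector of a simple module. Hence the simple modules of rank $0$ are the $S_v$, and a module is strict if and only if it has no non-zero submodule or quotient of rank $0$.

The kernels of the maps $u_{i1}\cdots u_{ij}$ form a submodule of rank $0$, and the cokernels of the maps $d_{ij}\cdots d_{i1}$ form a quotient of rank $0$. Thus $M$ is strict if and only if all $u_{ij}$ are injective and all $d_{ij}$ are surjective. This means that $M_{ij}$ is the image of $\prod_{l\leq j}(A_{i0}-\xi_{il})$. The dimensions of these images determine the class of $A_{i0}$. Conversely, the images attached to a solution form a strict module.
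\end{proof}

\begin{lemma}\label{simples}
Every root $\beta$ of determinant $1$ is a sum of dimension vectors $\tau_t$ of simple modules, with $\sum_tp(\tau_t)\geq p(\beta)$.
\end{lemma}
\begin{proof}
We first check that $\Rep(\beta)\neq\emptyset$. In rank $0$, take a sum of modules $S_v$. In positive rank, sort each sequence $(\beta_{i,x,l})_l$ in decreasing order. This gives the weight of a root tuple $\bD$. By (D), some tuple $\bD'$ of classes in the closures has a solution, so that $\Rep(\alpha(\bD'))\neq\emptyset$. Both $\beta-\alpha(\bD)$ and $\alpha(\bD)-\alpha(\bD')$ are sums of vectors $\delta_v$, and we add the corresponding modules $S_v$. The lemma now follows from (C), by induction on the height of $\beta$.
\end{proof}

\subsection{Varieties of filtered modules}
We enlarge $(S_a)_{a\in I}$ to a finite family $(S_a)_{a\in\tI}$ in one of two ways:
\begin{itemize}
\item by adding pairwise non-isomorphic non-rigid simple modules;
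\item or by adding a single non-zero module $T$ with $\Hom(T,S_a)=\Hom(S_a,T)=0$ for all $a\in I$.
\end{itemize}
In both cases $\Hom(S_a,S_{a'})=0$ for $a\neq a'$, and for $a\notin I$ all the members other than $S_a$ are simple. We still write $\delta_a=\dv S_a$. By (A), the integers $c_{aa}=2$ and $c_{aa'}=(\delta_a,\delta_{a'})$ form a symmetric generalized Cartan matrix.

Let $\tilde\fg$ be its Kac--Moody algebra. Let $\tilde\fn$ be the subalgebra generated by the $F_a$, graded by $\N^{\tI}$. It is the sum of the subalgebra $\fn_J$ generated by the $F_v$, $v\in J$, and of the ideal $\fu$ formed by the other root spaces. This ideal is a module for the semisimple Lie algebra $\fl$ generated by the $E_v$ and the $F_v$, which is a sum of copies of $\mathfrak{sl}_n$.

Let $\mathscr N$ be the set of $\nu\in\N^{\tI}$ with $\nu_a\leq1$ for $a\notin I$. For $\nu\in\mathscr N$, let $X_\nu\subset\Rep(\sum_a\nu_a\delta_a)$ be the constructible set of the modules that have a filtration with $\nu_a$ factors $S_a$ for each $a$. The goal of this section is the following result.

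\begin{proposition}\label{crystal}
The set $X_\nu$ contains a strict module if and only if $\Sym(\fu)$ has a highest weight vector for $\fl$ of degree $\nu$.
\end{proposition}

For $M\in X_\nu$, let $\eps_a(M)$ be the largest $c$ such that $S_a^c$ is a quotient of $M$, and let $\rho_aM$ be the kernel. We claim that
\begin{equation}\label{kernel}
\rho_aM\in X_{\nu-ca},\qquad\Hom(\rho_aM,S_a)=0 .
\end{equation}
If $a\in I$, a non-zero map $M\to S_a$ is an isomorphism on the first factor of the filtration on which it is non-zero, so its kernel lies in $X_{\nu-a}$. The vanishing comes from $\Ext^1(S_a,S_a)=0$. If $a\notin I$, then $S_a$ has a composition factor that occurs in no other member, so $c\leq\nu_a$. For $c=1$, the composition factors of the kernel are other members of the family, and \eqref{kernel} follows. For $c=0$ only the first assertion of \eqref{kernel} will be needed when $a\notin I$ and $\nu_a=1$. For $c\geq1$, \eqref{kernel} shows that $\rho_aM$ is the only submodule with quotient $S_a^c$.

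Dually, let $\eps_a^*(M)$ be the largest $c$ such that $S_a^c$ is a submodule of $M$, and let $\rho_a^*M$ be the quotient. Let $B_\nu$ be the set of irreducible components of $\overline{X_\nu}$. For $b\in B_\nu$, we denote by $\eps_a(b)$ and $\eps_a^*(b)$ the generic values on $b$.

\begin{lemma}\label{bundle}
The variety $\overline{X_\nu}$ is equidimensional. For $1\leq c\leq\nu_a$, the map $\rho_a$ induces a bijection
$$\{b\in B_\nu:\eps_a(b)=c\}\longrightarrow\{b\in B_{\nu-ca}:\eps_a(b)=0\}.$$
A generic point of $b$ is a generic extension of $S_a^c$ by a generic point of $\rho_ab$. The dual statements hold for $\rho_a^*$.
\end{lemma}
\begin{proof}
For a constructible set $Y\subset\Rep(\beta)$, put $\kappa(Y)=\dim Y-\dim\GL(\beta)+\frac12(\beta,\beta)$. Let $O$ be the orbit of $S_a^c$, and let $\delta=c\delta_a$. If $a\in I$, then $\kappa(O)=-c^2+c^2=0$. If $a\notin I$, then $c=1$, and we write $\kappa_a=\kappa(O)$.

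Let $Y\subset\Rep(\beta)$ be an irreducible, locally closed and $\GL(\beta)$-stable set of modules $N$ with $\Hom(N,S_a)=0$. Write $\beta\cdot\delta$ for the ordinary dot product over the vertices. The block triangular modules with given diagonal blocks $N\in Y$ and $S\in O$ form a vector space. By (A), its dimension is
$$\beta\cdot\delta+\dim\Ext^1(S,N)-\dim\Hom(S,N)=\beta\cdot\delta-(\beta,\delta).$$
These spaces therefore form a vector bundle $\mathscr E$ over $Y\times O$. Let $P\subset\GL(\beta+\delta)$ be the block triangular subgroup; it has codimension $\beta\cdot\delta$. The map $\GL(\beta+\delta)\times_P\mathscr E\to\Rep(\beta+\delta)$ is injective, since the submodule $N$ is unique. Its image $Y[c]$ is irreducible, and $\kappa(Y[c])=\kappa(Y)+\kappa(O)$. Moreover, a generic point of $Y[c]$ determines a generic point of $Y$.

We now show by induction on $\nu$ that every component of $\overline{X_\nu}$ has $\kappa=\sum_{a\notin I}\nu_a\kappa_a$. For $\nu\neq0$, the sets $\{\eps_a=c\}$ with $c\geq1$ cover $X_\nu$. Each of them is obtained by the construction above from the open subset $\{\Hom(\cdot,S_a)=0\}$ of $X_{\nu-ca}$, which is also $\{\eps_a=0\}$. So the components of its closure correspond to the components of $\overline{X_{\nu-ca}}$ with $\eps_a=0$, and they have the stated value of $\kappa$. As they all have the same dimension, they are components of $\overline{X_\nu}$.
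\end{proof}

We set $\rho_ab=b$ if $\eps_a(b)=0$, and similarly for $\rho_a^*$. If $b\in B_\nu$ and $\nu+a\in\mathscr N$, Lemma \ref{bundle} defines a component $\tf_ab\in B_{\nu+a}$ by
$$\rho_a(\tf_ab)=\rho_ab,\qquad\eps_a(\tf_ab)=\eps_a(b)+1 .$$
Every component is obtained from the zero module by a sequence of operators $\tf_a$.

\subsection{Identification of the crystal}
Put $\Psi_a(b)=(\rho_a^*b,\eps_a^*(b))$. This map is injective by Lemma \ref{bundle}.

\begin{lemma}\label{rules}
Let $\Psi_a(b)=(b',s)$ with $b'\in B_{\nu'}$, and let $h=\sum_{a'}c_{aa'}\nu'_{a'}$.
\begin{enumerate}
\item If $a'\neq a$, then $\eps_{a'}(b)=\eps_{a'}(b')$. If $\tf_{a'}b$ is defined, then $\Psi_a(\tf_{a'}b)=(\tf_{a'}b',s)$.
\item If $\tf_ab$ is defined, then $\eps_a(b)=\max(\eps_a(b'),s+h)$, and
$$\Psi_a(\tf_ab)=\begin{cases}(\tf_ab',s)&\text{if }\eps_a(b')>s+h,\\ (b',s+1)&\text{otherwise.}\end{cases}$$
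\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $\Hom(S_a,S_{a'})=0$, every submodule $S_a^s$ of $M$ lies in the kernel of every map $M\to S_{a'}^c$. Hence $\rho_a^*$ preserves $\eps_{a'}$, $\rho_{a'}$ preserves $\eps_a^*$, and $\rho_a^*\rho_{a'}=\rho_{a'}\rho_a^*$. By Lemma \ref{bundle}, this also holds for components. As $\rho_{a'}(\tf_{a'}b)=\rho_{a'}b$, we get $\eps_a^*(\tf_{a'}b)=s$. The components $\rho_a^*(\tf_{a'}b)$ and $\tf_{a'}b'$ have the same $\eps_{a'}$ and the same image under $\rho_{a'}$, so they are equal.

(2) Suppose first that $a\in I$. A generic point of $b$ is a generic extension $0\to S_a^s\to M\to M'\to0$, which gives an exact sequence
$$0\to\Hom(M',S_a)\to\Hom(M,S_a)\to\C^s\to\Ext^1(M',S_a).$$
The last map is the class of the extension, so it has maximal rank. By (A), its target has dimension $\eps_a(b')-h$. This proves the formula for $\eps_a(b)$.

Let $N=\rho_aM$. Then $\rho_a\rho_a^*M=(N+S_a^s)/S_a^s$ and $\rho_a^*\rho_aM=N/(N\cap S_a^s)$ are isomorphic. Let $b_0=\rho_a\rho_a^*b=\rho_a^*\rho_ab$; it is unchanged when $b$ is replaced by $\tf_ab$. Let $r$ be the number of factors $S_a$ removed in passing from $b$ to $b_0$, and let $m=-(\delta_a,\dv b_0)$. Then $\eps_a(b')=r-s$ and $h=2(r-s)-m$, so that
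$$\eps_a(b)=r-s+\max(0,r-m).$$
Replacing $b$ by $\tf_ab$ increases both $r$ and $\eps_a$ by one. So $s$ is unchanged if $r<m$, and it increases by one otherwise. The inequality $r<m$ is equivalent to $\eps_a(b')>s+h$. Finally, $\rho_a^*(\tf_ab)$ is determined by its image $b_0$ under $\rho_a$ and by its degree. It is therefore $\tf_ab'$ in the first case and $b'$ in the second.

Suppose now that $a\notin I$. Then $S_a$ does not occur in $b$, so $b'=b$, $s=\eps_a(b)=0$ and $h\leq0$. A generic point of $\tf_ab$ is a generic extension $0\to N\to M\to S_a\to0$, and $\dim\Ext^1(S_a,N)=-h$. It splits if and only if $h=0$. It remains to see that it splits whenever $M$ has a submodule $T'\simeq S_a$. The module $M/(N+T')$ is a quotient of both $S_a$ and $M/T'$. The composition factors of $M/T'$ are other members of the family, and none of these is a quotient of $S_a$. Hence $M=N\oplus T'$.
\end{proof}

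\begin{proof}[Proof of Proposition \ref{crystal}]
Take a sequence $a_1,a_2,\ldots$ in which every element of $\tI$ occurs infinitely often. Applying $\Psi_{a_1},\Psi_{a_2},\ldots$ in turn reduces any component $b$ to the zero module, and encodes $b$ injectively by a string of integers $(s_1,s_2,\ldots)$. By Lemma \ref{rules}, the string of $\tf_ab$, and the numbers $\eps_a(b)$ for $a\in I$, are computed from the string of $b$ by rules that depend only on the Cartan matrix.

By Kashiwara's embedding theorem \cite[Theorem 2.2.1]{Kas93}, the crystal $B(\infty)$ of $\tilde\fg$ satisfies the same rules. On both sides, all the elements are obtained from the element of degree $0$ by the operators $\tf_a$. We thus get bijections $B_\nu\simeq B(\infty)_\nu$ for $\nu\in\mathscr N$, which commute with the $\tf_a$ and preserve $\eps_v$ for $v\in J$. They do not depend on the sequence, because they commute with the $\tf_a$. Choosing $a_1=v$ shows that they also preserve $\eps_v^*$.

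Strictness is an open condition. So $X_\nu$ contains a strict module if and only if $B(\infty)_\nu$ contains an element with $\eps_v=\eps_v^*=0$ for all $v\in J$. Now $B(\infty)$ labels the canonical basis of $U=U(\tilde\fn)$. The basis vectors with $\eps_v>0$ span $F_vU$, and those with $\eps_v^*>0$ span $UF_v$; see \cite[\S14.3 and \S33.1]{Lus93}. The condition is therefore that $U/(\fn_JU+U\fn_J)$ is non-zero in degree $\nu$.

We have $U/U\fn_J\simeq U(\fu)$, and left multiplication by $\fn_J$ becomes the adjoint action. The $\fl$-module $U(\fu)\simeq\Sym(\fu)$ is a sum of finite-dimensional modules. Its $\fn_J$-coinvariants are thus identified with its highest weight vectors.
\end{proof}

\section{From the crystal to the roots}\label{secroots}
Let $\fg_I\subset\tilde\fg$ be the Kac--Moody algebra attached to $I$, and let $\fn_I$ be generated by the $F_a$, $a\in I$. The map $\pi(\nu)=\sum_a\nu_a\delta_a$ from $\Z^I$ to the weights preserves the bilinear forms. The Weyl group of $\fg_I$ acts on weights by the reflections $s_a$ in the real roots $\delta_a$, and it preserves determinants.

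A weight $\gamma$ is \emph{dominant} if $(\gamma,\delta_a)\leq0$ for all $a\in I$. For instance, the dimension vector of a non-rigid simple module is dominant. For such a $\gamma$, let $V(\gamma)$ be the irreducible $\fg_I$-module with a highest weight vector on which $H_a$ acts by $-(\gamma,\delta_a)$. We grade all the modules by weights: this vector has degree $\gamma$, and $F_a$ raises degrees by $\delta_a$. Inclusions and isomorphisms of modules are understood to be graded.

If $\beta=\alpha(\bD)$, let $V_\beta$ be the irreducible $\fl$-module with a highest weight vector of degree $\beta$. Its graded character is $s_\bD$, with $n$ variables in each alphabet. Let $R^{\mathrm{re}}$ and $R^{\mathrm{im}}$ be the sets of weights of the real and imaginary root tuples of size at most $n$. They consist of the roots $\beta$ of determinant $1$ and rank between $1$ and $n$ such that $(\beta,\delta_v)\leq0$ for all $v\in J$.

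\subsection{The roots of the rigid subalgebra}
\begin{lemma}\label{rootlemma}
\begin{enumerate}
\item All the degrees that occur in $\fn_I$ are roots of determinant $1$. If $\gamma$ is a dominant imaginary root of determinant $1$, all the degrees that occur in $V(\gamma)$ are imaginary roots of determinant $1$.
\item Every real root of determinant $1$ and rank at most $n$ occurs in $\fn_I$ with multiplicity one.
\item If $\beta\in R^{\mathrm{im}}$, then $V_\beta\subset V(\gamma)$ for some dominant imaginary root $\gamma$ of determinant $1$ and rank at most $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a weight space of $\fn_I$ or of $V(\gamma)$ that is not spanned by a generator. It belongs to an $a$-string which starts at an earlier weight space, say of degree $\beta_0$. Its degree then lies on the segment from $\beta_0$ to $s_a\beta_0$. By induction $\beta_0$ is a root. Root strings in the direction of a real root are unbroken \cite[Proposition 5.1]{Kac90}, so the degree is a root. By convexity its norm is at most $(\beta_0,\beta_0)$, so it is imaginary if $\beta_0$ is.

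(2) Let $\beta$ be such a root. A root of $\fg_I$ over $\beta$ has norm $2$, hence multiplicity one. We show by induction on the height of $\beta$ that there is exactly one. By Lemma \ref{simples}, $\beta$ is a sum of dimension vectors of simple modules. As $(\beta,\beta)>0$, one of these has a positive product with $\beta$. This module must be rigid, so $t=(\beta,\delta_a)>0$ for some $a\in I$.

If $\beta=\delta_a$, then $s_a$ makes every root over $\beta$ negative, so the simple root $a$ is the only one. Suppose that $\beta\neq\delta_a$. If $s_a\beta$ were negative, then $t\delta_a=\beta+(-s_a\beta)$ would be the dimension vector of a module with a summand of dimension vector $\beta$. Since $(t\delta_a,\delta_a)=2t$, this module would have at least $t$ composition factors $S_a$, and therefore no others. Then $\beta$ would be a multiple of $\delta_a$, which is absurd. So $s_a\beta$ is a smaller root, and $s_a$ exchanges the roots over $\beta$ with those over $s_a\beta$.

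(3) Imaginary roots stay positive under reflections. Lowering the height with the $s_a$, we reach a dominant root $\gamma$, and $\beta$ is the degree of an extremal vector of $V(\gamma)$. This vector is killed by the $E_v$, because $(\beta,\delta_v)\leq0$.
\end{proof}

Put $\fu_0=\fu\cap\fn_I$. A vector of $\fu_0$ of degree $\beta\in R^{\mathrm{re}}$ is killed by the $E_v$, since $\beta-\delta_v$ has norm at least $4$. So, in ranks at most $n$, Lemma \ref{rootlemma} gives
\begin{equation}\label{uzero}
\fu_0\simeq\bigoplus_{\beta\in R^{\mathrm{re}}}V_\beta\ \oplus\ \bigoplus_{\beta\in R^{\mathrm{im}}}V_\beta^{\oplus n_\beta}
\end{equation}
for some integers $n_\beta\geq0$.

\subsection{Reduction to simple modules}
\begin{lemma}\label{prv}
Let $\gamma$ be a dominant weight of rank at most $n$ with $\Rep(\gamma)\neq\emptyset$. There are dimension vectors $\gamma_1,\ldots,\gamma_m$ of non-rigid simple modules such that $V(\gamma)\subset V(\gamma_1)\otimes\cdots\otimes V(\gamma_m)$.
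\end{lemma}
\begin{proof}
Taking composition factors, we can write $\gamma=\gamma_1+\cdots+\gamma_m+\pi(\nu)$, with the $\gamma_t$ as in the statement and $\nu\in\N^I$. We choose such an expression with $\sum_tp(\gamma_t)$ maximal, and we put $\gamma_0=\sum_t\gamma_t$.

Every connected component of the support of $\nu$ contains some $a$ with $(\gamma_0,\delta_a)\neq0$. Otherwise, the restriction $\nu'$ of $\nu$ to this component has a non-positive product with all the simple roots of $\fg_I$, so it is an imaginary root \cite[Theorem 5.4]{Kac90}. Then $\pi(\nu')$ is a root with $p\geq1$ by Lemma \ref{rootlemma}. Decomposing it by Lemma \ref{simples} contradicts maximality.

By \cite[Proposition 11.2]{Kac90}, it follows that $V(\gamma_0)$ has a non-zero weight space at depth $\nu$ below its highest weight. So does $\bigotimes_tV(\gamma_t)$, which contains $V(\gamma_0)$. Thus $\nu=\sum_t\nu_t$, where $\nu_t$ is the depth of a weight of $V(\gamma_t)$. Each $\beta_t=\gamma_t+\pi(\nu_t)$ is a root by Lemma \ref{rootlemma}. By \cite[Proposition 11.4]{Kac90}, $p(\beta_t)\geq p(\gamma_t)$, with equality only if the weight is extremal. A strict inequality is excluded by Lemma \ref{simples} and maximality.

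The highest weight of $V(\gamma)$ is therefore a sum of extremal weights of the $V(\gamma_t)$. We conclude with the Parthasarathy--Ranga Rao--Varadarajan theorem of Kumar and Mathieu, which holds for every symmetrizable Kac--Moody algebra \cite{Lit94}. It states that the dominant conjugate of a sum of extremal weights of two integrable highest weight modules is the highest weight of a summand of their tensor product. The case of $m$ factors follows by induction.
\end{proof}

\subsection{The criterion over the complex numbers}
Let $\alpha=\alpha(\bC)$, and let
$$\mathscr V=\Sym\Big(\bigoplus_{\beta\in R^{\mathrm{re}}}V_\beta\Big)\otimes\bigoplus_{m\geq0}\Big(\bigoplus_{\beta\in R^{\mathrm{im}}}V_\beta\Big)^{\otimes m}.$$
The condition of Theorem \ref{main} says that $V_\alpha\subset\mathscr V$. For $a\notin I$, the part of $\fu$ of degree one in $F_a$, and of degree zero in the other added generators, is the integrable $\fg_I$-module generated by $F_a$. It is isomorphic to $V(\delta_a)$.

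\begin{proof}[Proof of Theorem \ref{main} for $K=\C$]
Suppose that $\bC$ has a solution, and let $M$ be the corresponding strict module. Let $M_1$ be the largest submodule of $M$ whose composition factors are all rigid. Let $T$ be the smallest submodule of $M/M_1$ such that the quotient has only rigid composition factors. Then $\Hom(S_a,T)=\Hom(T,S_a)=0$ for all $a\in I$, so $\gamma=\dv T$ is dominant by (A).

If $T\neq0$, we add it to the family. In any case $M$ lies in some $X_\nu$, and Proposition \ref{crystal} gives $V_\alpha\subset\Sym(\fu_0)\otimes V(\gamma)$. By Lemma \ref{prv} and Lemma \ref{rootlemma}(1), in ranks at most $n$, the $\fl$-module $V(\gamma)$ is contained in a tensor product of sums of modules $V_\beta$ with $\beta\in R^{\mathrm{im}}$. Together with \eqref{uzero}, this shows that $V_\alpha\subset\mathscr V$.

Conversely, suppose that $V_\alpha\subset\mathscr V$. By \eqref{uzero}, Lemma \ref{rootlemma}(3) and Lemma \ref{prv},
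$$V_\alpha\subset\Sym(\fu_0)\otimes V(\gamma_1)\otimes\cdots\otimes V(\gamma_m),$$
where the $\gamma_t$ are dimension vectors of non-rigid simple modules. Even if some of them coincide, we can choose these modules to be pairwise non-isomorphic. We add them to the family. The tensor product above is then contained in the part of $\Sym(\fu)$ of degree one in each added generator. Proposition \ref{crystal} yields a strict module of dimension vector $\alpha$, and Lemma \ref{dictionary} yields a solution.
\end{proof}

\section{Counting solutions over finite fields}\label{secfinite}
\subsection{The generating series}
Let $K=\F_q$. In this section all weights have non-negative entries. We use Green's characteristic map as in \cite[Chapter IV]{Mac95}, with one alphabet $X_f$ for each Frobenius orbit $f\subset\overline\F_q^\times$. We write $d_f=|f|$ and $q_f=q^{d_f}$. The indicator function of a class is sent to $\prod_fq_f^{-n(\mu(f))}P_{\mu(f)}(X_f;q_f^{-1})$.

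Let $\beta$ be a $\sigma$-invariant weight of rank $r$. Let $\psi_{\beta,i}$ be the class function on $G=\GL(r,\F_q)$ with characteristic $\prod_{f,l}e_{\beta_{i,f,l}}(X_f)$. By the positivity and triangularity of the Kostka and Kostka--Foulkes matrices, $\psi_{\beta,i}$ is non-negative. Its support is the closure of the class whose partitions $\mu(x)'$ are the sorted sequences $(\beta_{i,x,l})_l$. We set
$$\Phi(\beta)=\frac{q^{-(k-2)\binom r2}}{|G|}\sum_{A_1\cdots A_k=I_r}\psi_{\beta,1}(A_1)\cdots\psi_{\beta,k}(A_k).$$
Thus $I_n\in\overline{C_1}\cdots\overline{C_k}$ if and only if $\Phi(\alpha(\bC))\neq0$. By unitriangularity, the number of solutions in the classes themselves is an explicit linear combination of values of $\Phi$.

Put $H_\lambda(t)=t^{-n(\lambda')}\prod_{\square\in\lambda}(t^{h(\square)}-1)$, where $h(\square)$ is the hook length. We define $\LL$ by
$$\Omega(t;Z)=\sum_\lambda H_\lambda(t)^{k-2}\prod_{i=1}^ks_\lambda\!\left[\frac{Z_i}{t-1}\right]=\exp\sum_{j\geq1}\frac{\LL(t^j;Z_1^j,\ldots,Z_k^j)}{j}.$$
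The Schur coefficients of $\LL$ are rational functions of $t$. They lie in $\Z((t))$, because the plethystic logarithm preserves integrality.

We view $\LL$ as the character of a virtual representation of a product of $k$ linear groups, each acting on a space with basis the pairs $(x,l)$. If a permutation $\tau$ of these bases fixes a weight $\beta$, we denote by $\LL_\beta^\tau(t)$ its trace on the weight space $\beta$. This trace depends only on the non-zero entries of $\beta$ and on the way $\tau$ permutes them.

\begin{proposition}\label{formula}
With variables $y_{i,x,l}$, and with signs depending only on $\beta$,
$$\sum_{\sigma\beta=\beta}\pm\Phi(\beta)\,y^\beta=\exp\Bigg(\sum_{d\geq1}\frac{q^d-1}{d}\sum_{\substack{\sigma^d\beta=\beta\\ \det\beta=1}}\LL_\beta^{\sigma^d}(q^d)\,y^{\beta+\sigma\beta+\cdots+\sigma^{d-1}\beta}\Bigg).$$
\end{proposition}
\begin{proof}
By the formula of Frobenius,
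$$\Phi(\beta)=q^{-(k-2)\binom r2}\sum_\chi\left(\frac{|G|}{\chi(1)}\right)^{k-2}\prod_i\langle\chi,\psi_{\beta,i}\rangle .$$
Say that a character $\theta$ of $\F_{q^d}^\times$ has degree $d$ if its Frobenius orbit has $d$ elements. The irreducible characters $\chi$ are labelled by families of partitions $\lambda(\theta)$, indexed by these orbits. The characteristic of $\chi$ is $\prod s_{\lambda(\theta)}(Y_\theta)$, where
$$p_j(Y_\theta)=(-1)^{jd-1}\sum_{x\in\F_{q^{jd}}^\times}\theta(Nx)\,p_{jd/d_f}(X_f).$$
Here $N$ is the norm to $\F_{q^d}$ and $f$ is the orbit of $x$. Moreover $|G|/\chi(1)=q^{\binom r2}\prod H_{\lambda(\theta)}(q^d)$. All this is in \cite[IV.4 and IV.6]{Mac95}.

For the scalar product of class functions, $p_s(X_f)$ has square norm $s/(q_f^s-1)$. So pairing with $\prod_{f,l}\sum_me_m(X_f)z_{f,l}^m$ is the algebra morphism $p_s(X_f)\mapsto(-1)^{s-1}p_s(z_f)/(q_f^s-1)$. For the $i$-th class, we substitute $z_{f,l}=(-1)^{d_f-1}\prod_{x\in f}y_{i,x,l}$. This produces the signs of the statement, and it cancels those of $p_j(Y_\theta)$:
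$$p_j(Y_\theta)\longmapsto\frac{\operatorname{tr}(M_{i,\theta}^j)}{q^{jd}-1},\qquad M_{i,\theta}=\hat\theta\,(D_i\sigma)^d .$$
Here $D_i$ and $\hat\theta$ are the diagonal matrices with entries $y_{i,x,l}$ and $\hat\theta(x)$, for an extension $\hat\theta$ of $\theta$ to $\overline\F_q^\times$. (One may keep only finitely many orbits of variables, so that these matrices are finite.) The left-hand side of the proposition is therefore the product, over the orbits, of $\Omega(q^d;M_{1,\theta},\ldots,M_{k,\theta})$.

Every character of $\F_{q^m}^\times$ is of the form $\theta\circ N$, for a unique $\theta$ of degree dividing $m$. So the logarithm of this product is
$$\sum_{d\geq1}\frac1d\sum_{\theta}\LL(q^d;M_{1,\theta},\ldots,M_{k,\theta}),$$
where $\theta$ now runs over all the characters of $\F_{q^d}^\times$. Only the weight spaces fixed by $\sigma^d$ contribute to this trace. The weight $\beta$ contributes $\theta(\det\beta)\,\LL_\beta^{\sigma^d}(q^d)\,y^{\beta+\cdots+\sigma^{d-1}\beta}$. It remains to sum over $\theta$.
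\end{proof}

\subsection{A congruence}
The numbers $\LL_\beta^\tau(q)$ can have either sign. What we need is that they do not vanish.

\begin{lemma}\label{congruence}
Let $\beta$ be a weight of rank $r\geq1$, fixed by $\tau$. If $\beta$ is not a root, then $\LL_\beta^\tau=0$. If it is a root, then $\LL_\beta^\tau(q)\neq0$ for every integer $q\geq2$.
\end{lemma}
\begin{proof}
Let $g$ be the greatest common divisor of the entries of $\beta$, and let $q_1\equiv1\bmod g$ be a large prime. To each non-zero entry $u$ of $\beta$, we attach a new eigenvalue $\xi_u\in\overline\F_{q_1}^\times$, with $\xi_{\tau u}=\xi_u^{q_1}$. We require that the eigenvalues of each class be distinct, and that they be \emph{generic}. This means that $\xi^\beta=1$, whereas $\xi^{\beta'}\neq1$ for every weight $\beta'$ of rank strictly between $0$ and $r$ whose entries are at most those of $\beta$.

Such eigenvalues exist. Indeed, for a primitive $g$-th root of unity $\zeta$, the equation $\xi^{\beta/g}=\zeta$ defines a coset of a connected torus. The other conditions remove a bounded number of proper closed subsets, and the Lang--Weil estimate applies.

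Let $\mathscr U$ be the variety of solutions in the semisimple classes with these eigenvalues, and with multiplicities $\beta$. All these solutions are absolutely irreducible, so $\PGL(r)$ acts freely on $\mathscr U$. For these classes, each function $\psi_{\beta,i}$ is a power of $q_1$ times an indicator function, and only one term of Proposition \ref{formula} contributes. We obtain
$$\frac{|\mathscr U(\F_{q_1})|}{|\PGL(r,\F_{q_1})|}=R(q_1),\qquad R(t)=\pm t^a(t-1)^2\,\LL_\beta^\tau(t),$$
where the sign and $a\in\Z$ do not depend on $q_1$. The rational function $R$ takes integer values at infinitely many integers, so it is a polynomial. Its coefficients are integers, because it lies in $\Z((t))$.

Over $\C$, and for generic eigenvalues, $\mathscr U$ is non-empty if and only if $\beta$ is a root, by (D). In that case $\mathscr U/\PGL(r)$ is smooth \cite[Theorem 2.1.5]{HLRV11} and connected \cite[Theorem 1.1.1]{HLRV13}, so $\mathscr U$ is irreducible. Emptiness and geometric irreducibility are constructible properties. They therefore persist for all generic eigenvalues in large characteristic. So $R=0$ if $\beta$ is not a root, and otherwise $R$ is monic, by the Lang--Weil estimate.

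Finally, for $|\lambda|=r$ we have
$$H_{\lambda'}(t^{-1})=(-t)^{-r}H_\lambda(t),\qquad s_{\lambda'}\!\left[\frac Z{t^{-1}-1}\right]=(-t)^rs_\lambda\!\left[\frac Z{t-1}\right].$$
Hence $\Omega(t^{-1};Z)=\Omega(t;t^2Z_1,Z_2,\ldots,Z_k)$, and $\LL_\beta^\tau(t^{-1})=t^{2r}\LL_\beta^\tau(t)$. So $R$ is palindromic, and its lowest non-zero coefficient is $1$. Up to a power of $q$, the integer $R(q)$ is congruent to $1$ modulo $q$.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{allq}]
If $\Phi(\alpha(\bC))\neq0$, then Proposition \ref{formula} and the first part of Lemma \ref{congruence} give an expression \eqref{traces}.

For the converse, say that a $\sigma$-invariant weight $\beta$ is \emph{solvable over $\F_q$} if $\Phi(\beta)\neq0$. By the usual description of nilpotent orbit closures, this means that there are matrices $A_i$ over $\F_q$, with product the identity, that have the following property. Over $\overline\F_q$, the generalized $x$-eigenspace of $A_i$ has a flag with steps of dimensions $\beta_{i,x,l}$, which $A_i-x$ lowers by one step. Taking direct sums shows that sums of solvable weights are solvable. Restricting scalars shows that if $\beta$ is solvable over $\F_{q^d}$, then $\beta+\cdots+\sigma^{d-1}\beta$ is solvable over $\F_q$.

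It thus suffices to show that every $\sigma$-invariant root $\beta$ of positive rank and determinant $1$ is solvable. We argue by induction on the rank, for all finite fields at once. Suppose that $\beta$ has an expression as in \eqref{traces} with several terms, or with one term and $d_1>1$. Then the $\beta_t$ have smaller ranks, and we are done. Otherwise, a single term contributes to $y^\beta$ in Proposition \ref{formula}. So $\Phi(\beta)=\pm(q-1)\LL_\beta^\sigma(q)$, which is non-zero by Lemma \ref{congruence}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{split}]
The \emph{pattern} of a tuple $\bC$ consists of its partitions $\mu_i(x)$, together with the set of relations $\prod_{i,x}x^{a_{i,x}}=1$ among its eigenvalues, with $0\leq a_{i,x}\leq n$. The eigenvalues themselves are kept only as labels. For given $n$ and $k$ there are finitely many patterns, and the criterion \eqref{criterion} depends only on the pattern.

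For split classes over $\F_q$, the map $\sigma$ acts trivially on the relevant weights. Proposition \ref{formula} and unitriangularity then show that the number of solutions is $N(q)$, for a rational function $N$ that depends only on the pattern. Applying this to the extensions of $\F_q$, we see that there is a solution over $\overline\F_q$ if and only if $N\neq0$.

Now let $K$ be any algebraically closed field. Consider the subring of $K$ generated by the eigenvalues and their inverses, by the inverses of the differences of distinct eigenvalues, and by the inverses of the non-zero elements $\prod x^{a_{i,x}}-1$. Its closed points have finite residue fields, and specializing at them preserves the pattern. The solutions form a constructible set over this ring. By Chevalley's theorem, solvability over $K$ is equivalent to geometric solvability at the closed points of some dense open set. So $\bC$ has a solution if and only if $N\neq0$.

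The multiplicative group of the algebraic closure of a finite field embeds in $\C^\times$. Hence every pattern that occurs over $K$ also occurs over $\C$. There, Section \ref{secroots} shows that $N\neq0$ is equivalent to the criterion. This proves Theorem \ref{main}. Theorem \ref{split} follows by taking $q_0$ beyond the real zeros of the finitely many non-zero functions $N$.
\end{proof}

\section{Explicit computations with small classes}\label{secexamples}
We first check the criterion against two classical results, both with $k=3$.

\subsection{A class of degree 1}
Let $C_3$ be the class of $\mathrm{diag}(c,1,\ldots,1)$ with $c\neq1$. Its Schur function has one row in each alphabet, so we may reduce $Z_{3,1}$ and $Z_{3,c}$ to one variable each. A contributing root tuple that does not involve $c$ has a scalar third class, and therefore has size $1$. These tuples are $(x,x^{-1},1)$. By Cauchy's identity, their symmetric powers add up to
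$$\prod_x\sum_\rho s_\rho(Z_{1,x})\,s_\rho(Z_{2,x^{-1}}).$$
Exactly one further root tuple is used. If it has size $r$, its weight has norm $\sum\beta_{1,x,l}^2+\sum\beta_{2,x,l}^2-2r+2$. So it is a root exactly when all the entries of the first two classes are $0$ or $1$. It then contributes a product of elementary symmetric functions. By Pieri's rule, there is a solution if and only if
$$c\,\det C_1\det C_2=1\qquad\text{and}\qquad|\mu_1(x)'_l-\mu_2(x^{-1})'_l|\leq1\quad\text{for all }x,l .$$
These are the interlacing conditions for rank one perturbations (compare \cite{Tho80}).

\subsection{Two unipotent classes of index 2}
Suppose that the characteristic is not $2$, that $(A_1-1)^2=(A_2-1)^2=0$, and that $-1$ is the only eigenvalue of $A_3$. The contributing roots belong to a root system of type $D$, so they have rank at most $2$. The determinant excludes rank $1$. This leaves one real root tuple, with $s_\bD=s_{11}(Z_{1,1})\,s_{11}(Z_{2,1})\,s_{11}(Z_{3,-1})$.

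By Littlewood's identity, $h_m[s_{11}]$ is the sum of the $s_{\mu'}$ over the partitions $\mu$ of $2m$ with even parts. So there is a solution if and only if all the Jordan blocks of $A_1$ and $A_2$ have size $2$, and all those of $A_3$ have even size. This agrees with \cite{WW91}. The plethysm is essential here: $(s_{11})^2$ contains $s_{211}$, which would wrongly allow blocks of sizes $3$ and $1$.

\subsection{Finite fields}\label{limits}
Any three non-scalar classes of $\GL(2,\F_q)$ whose determinants multiply to $1$ form a root tuple. By Theorem \ref{allq}, the product of the classes of $\mathrm{diag}(a,1)$ and $\mathrm{diag}(b,1)$, with $a,b\neq1$, contains every non-scalar semisimple class of determinant $ab$. This matches the table of \cite{Mel14}.

For four classes of $\GL(2,\F_q)$ with irreducible characteristic polynomials, the polynomial in the proof of Lemma \ref{congruence} is $R(t)=t^2-4t+1$. It is negative at $2$ and $3$, where generic eigenvalues of this type do not exist. This is why the proof of Theorem \ref{allq} rests on a congruence rather than on an estimate.

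Finally, both hypotheses of Theorem \ref{split} are needed. A transvection of $\GL(2,\F_q)$ is a product of two transvections in exactly $q-2$ ways, so the criterion fails for $q=2$. Next, let $n\geq2$ and let $C$ have an irreducible characteristic polynomial. Then $C$, $C^{-1}$ and the class of transvections form a root tuple, so there is a solution over $\overline\F_q$. There is none over $\F_q$. Indeed, if $A$ and $A+uv^T$ have the same characteristic polynomial, then $v^TA^ju=0$ for all $j$, and irreducibility forces $u=0$ or $v=0$.

\end{document}
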